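# Arithmetic quantum unique ergodicity on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hecke eigenfunctions on $S^2$ equidistribute as their degree tends to infinity, both on the sphere and in phase space. This settles the mass equidistribution conjecture of Böcherer, Sarnak and Schulze-Pillot. The same argument gives equidistribution in the prime level aspect on the Hamilton quaternion algebra.

## 1. Introduction

Let $\mathcal O$ be the ring of Hurwitz quaternions. Let $\Gamma\subset SO(3)$ be the group of rotations $x\mapsto\alpha x\alpha^{-1}$ with $\alpha\in1+2\mathcal O$. For odd $e$, let $S_e\subset\Gamma$ consist of the rotations given by primitive $\alpha$ of norm $e$. The Hecke operators
$$A_p=\sum_{\gamma\in S_p}\gamma\qquad(p\text{ an odd prime})$$
are self-adjoint on $L^2(S^2)$, and commute with each other and with the Laplacian. They include the operators of Lubotzky, Phillips and Sarnak [LPS]. On $\mathcal O^\times$-invariant functions they are the Hecke operators of [BSS].

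**Theorem 1.** *Let $\psi_i$ be $L^2$-normalized spherical harmonics with degrees tending to infinity, each an eigenfunction of all the $A_p$. Then*
$$\int_{S^2}a\,|\psi_i|^2\longrightarrow\int_{S^2}a\qquad\text{for every }a\in C(S^2).$$
*More generally, $\langle B\psi_i,\psi_i\rangle\to\int_{S^*S^2}\sigma_B$ for every classical pseudodifferential operator $B$ of order zero with principal symbol $\sigma_B$. The measures are the invariant probability measures.*

**Previous results.** For $\mathcal O^\times$-invariant $\psi_i$, the first assertion is Conjecture 1 of Böcherer, Sarnak and Schulze-Pillot [BSS]. They derived it from unproved subconvexity bounds for triple product $L$-functions. Sanchez Garza [SG] recently obtained refinements under the Lindelöf hypothesis.

Unconditionally, Brooks, Le Masson and Lindenstrauss [BLL] proved equidistribution along a subsequence of density one, using a single averaging operator. Zelditch [Z] and VanderKam [V] treated random bases.

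The methods used on hyperbolic surfaces do not give Theorem 1. Lindenstrauss's proof [L] needs a hyperbolic geodesic flow. In the method of Holowinsky and Soundararajan [HS], weak subconvexity handles the forms whose adjoint $L$-value at $1$ is not too small. The remaining forms require Fourier expansions at a cusp. Nelson [N] discusses this obstruction for division algebras.

We deduce Theorem 1 from a result that also allows the level to vary. For odd $m$, the elements of $\Gamma$ of norm prime to $m$ map to
$$K_m=SO(3)\times PGL_2(\mathbb Z/m).$$
Let $K_m^1$ be the image of $SO(3)\times SL_2(\mathbb Z/m)$ in $K_m$.

**Theorem 2.** *Fix an odd $n$ and put $X=\mathbb P^1(\mathbb Z/n)$. Let $m_i$ be prime to $2n$, with a bounded number of distinct prime factors. Let $\rho_i$ be finite-dimensional unitary representations of $K_{m_i}$, and suppose that the least dimension of a $K^1_{m_i}$-constituent of $\rho_i$ tends to infinity. Let $f_i\in\ell^2(X)\otimes\rho_i$ be a bounded sequence of joint eigenvectors of the $A_p$, $p\nmid2nm_i$. Then*
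$$\|f_i(\xi)\|^2-\|f_i(\xi')\|^2\to0\qquad(\xi,\xi'\in X).$$

For example, take $\rho_i$ to be the Steinberg representation modulo a prime $q\to\infty$. The theorem then says that the mass of a quaternionic newform of level $nq$ equidistributes when pushed down to level $n$. Results of this type on division algebras were known for powerful levels; see the discussion in [NPS]. To my knowledge the prime level case is new.

**Method.** The Ramanujan bound holds for $\rho_i\otimes\bar\rho_i$ as well as for $\rho_i$. This lets us dominate any noncommutative polynomial in Hecke operators and test functions by the same polynomial in operators that extend walks on a product of trees. If equidistribution fails, a long word alternating between amplifiers and a test function has large norm. We show that on the space of walks this word has small norm, because different orderings of the primes contribute almost orthogonally.

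Several ingredients are classical: amplification by primes and their squares [IS], control of matrix coefficients by a tensor square [CHH], domination by creation operators [P], and Linnik's use of high powers in the large sieve, as in [DK]. We obtain no rate of convergence.

## 2. Results used

**(A) Trees.** The order $\mathcal O$ has class number one, and $\mathcal O^\times/\{\pm1\}\cong(\mathcal O/2\mathcal O)^\times$. Hence $\Gamma$ acts simply transitively on the restricted product of the vertex sets of the $(p+1)$-regular Bruhat–Tits trees, $p$ odd. Let $o$ be the base point, and put $|x,y|=\prod_pp^{\operatorname{dist}(x_p,y_p)}$. Then
$$S_eo=\{x:|o,x|=e\}\cong\mathbb P^1(\mathbb Z/e).$$
Elements of norm prime to $e$ act on the coordinates of this sphere at the primes dividing $e$ through $PGL_2(\mathbb Z/e)$.

**(B) The Ramanujan bound** [JL, D]. In a finite-dimensional unitary representation of $K_m$, we have $\|A_p\|\le2\sqrt p$ for $p\nmid2m$ on the orthogonal complement of the $K_m^1$-fixed vectors. If $SO(3)$ acts trivially, the joint eigenvalues there are $\sqrt p\,\lambda_g(p)$, where $g$ is a weight two newform with trivial character and level dividing $(4m)^2$.

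**(C) Symmetric squares** [GJ]. Let $g$ be such a newform and let $\nu\in\{1,2\}$. At unramified primes, $\lambda_g(p^\nu)$ is a sum of at most two terms $\lambda_\pi(p)$. Each $\pi$ is a nontrivial self-dual cuspidal representation of $GL_1$, $GL_2$ or $GL_3$ satisfying the Ramanujan bound. It is $g$, or $\operatorname{Sym}^2g$, or, when $g$ has complex multiplication, a constituent of $\operatorname{Sym}^2g$. Its conductor divides the fourth power of the level of $g$, and its archimedean component lies in a fixed finite list.

**(D) Orthogonality.** For fixed $\pi,\pi'$, each trivial or as in (C),
$$\sum_{P<p\le P^2}\frac{\lambda_\pi(p)\lambda_{\pi'}(p)}p\longrightarrow\mathbf 1_{\pi=\pi'}\log2 .$$
This follows by partial summation from the Rankin–Selberg prime number theorem, a consequence of [JS, Sh] and the Wiener–Ikehara theorem.

**(E) The large sieve** [TZ, Theorem 1.1 and the first remark after it]. Let $\pi$ range over the cuspidal representations of $GL_1,GL_2,GL_3$ over $\mathbb Q$ with finite-order central character and analytic conductor at most $Q$. Write $q_\pi$ for the conductor. For $N\ge Q^{19}$,
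$$\sum_\pi\Big|\sum_{m\le N,\ (m,q_\pi)=1}\beta(m)\lambda_\pi(m)\Big|^2\ll_\varepsilon N^{1+\varepsilon}\sum_m|\beta(m)|^2 .$$

**Notation.** Let $M_{[e]}$ denote the average over $S_e$. Given $\nu\in\{1,2\}$, a *$p$-step* moves the $p$-coordinate to one of the $d_p=(p+1)p^{\nu-1}$ vertices at distance $\nu$. Put
$$M_p=M_{[p^\nu]},\qquad T_p=\sqrt{d_p}\,M_p.$$
Thus $\sqrt{d_p}\,T_p$ is $A_p$ or $A_p^2-p-1$. These formulas, and the usual bound for spherical functions on a tree, give
$$\|A_p\|\le2\sqrt p\quad\Longrightarrow\quad\|T_p\|\le3,\qquad\|M_{[p^k]}\|\le(k+1)p^{-k/2}.\tag{1}$$
The formulas also show that on an eigenvector of $A_p$, the eigenvalue $\lambda_p$ of $T_p$ satisfies
$$|\lambda_p|\ge\tfrac12\quad\text{for at least one choice of }\nu.\tag{2}$$

## 3. Reduction to a rigidity theorem

Let $\Sigma$ be a finite set of primes containing those dividing $2n$. Let $V$ be the restricted product of the trees at $p\notin\Sigma$. The group $\Gamma_\Sigma$ of elements of norm prime to $\Sigma$ acts simply transitively on $V$. By (B), it acts transitively on $X$. Let $\Lambda$ be the stabilizer of a point $\xi_0\in X$. Then $\Lambda$ acts freely on $V$, and $\Lambda\backslash V=X$.

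For a unitary representation $\rho$ of $\Gamma_\Sigma$, let $\mathcal H(\rho)$ be the space of $\Lambda$-equivariant functions $\phi:V\to\rho$, with
$$\|\phi\|^2=\sum_{x\in\Lambda\backslash V}\|\phi(x)\|^2.$$
The formula $\phi(\gamma o)=\rho(\gamma)f(\gamma^{-1}\xi_0)$ identifies $\ell^2(X)\otimes\rho$ with $\mathcal H(\rho)$. It turns $A_p$ into the adjacency operator of the tree at $p$.

**Theorem 3.** *Suppose that $\|A_p\|\le2\sqrt p$ on both $\mathcal H(\rho)$ and $\mathcal H(\rho\otimes\bar\rho)$ for every $p\notin\Sigma$. If $v\in\mathcal H(\rho)$ is an eigenfunction of all these $A_p$, then $\|v(x)\|$ is constant.*

**Theorem 3 implies Theorem 2.** Suppose that one of the differences in Theorem 2 stays away from zero along a subsequence. Fix a nonprincipal ultrafilter on that subsequence. Let $\Sigma$ be the set of primes dividing $2nm_i$ for almost all $i$ in the sense of the ultrafilter. It is finite, and $\Gamma_\Sigma$ acts on the Hilbert ultraproduct $\rho$ of the $\rho_i$.

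The $f_i$ define a joint eigenfunction $v\in\mathcal H(\rho)$ with $\|v(x)\|$ nonconstant. The required bound on $\mathcal H(\rho)$ follows from (B).

Let $D_i$ be the least dimension of a $K^1_{m_i}$-constituent of $\rho_i$. Take unit vectors $u,u'\in\rho_i$, and let $J$ be the projection of $u\otimes\bar u'$ onto the $K^1_{m_i}$-fixed tensors. As an operator, $J$ is an intertwiner, so its singular values have multiplicity at least $D_i$. Hence
$$\|J\|_{HS}^2=|\langle Ju',u\rangle|\le D_i^{-1/2}\|J\|_{HS},$$
and $\|J\|_{HS}\to0$. By (B), it follows that $\|A_p\phi\|\le2\sqrt p\,\|\phi\|$ whenever $\phi\in\ell^2(X)\otimes\rho\otimes\bar\rho$ is a finite sum of elementary tensors. These are dense, so Theorem 3 gives a contradiction. ∎

**Theorem 2 implies Theorem 1.** Fix an odd $n$ and identify $X$ with $S_no$. For $\zeta\in\{1,\sqrt{-1}\}$ put
$$f_i(\gamma o)=\psi_i+\zeta\,\gamma\psi_i\qquad(\gamma\in S_n).$$
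This is an eigenvector of $A_p$ for $p\nmid2n$, because $\gamma o\mapsto\gamma\psi_i$ is an eigenfunction of the adjacency operator of each tree. Theorem 2, with $m_i=1$, gives
$$\langle\gamma\psi_i,\psi_i\rangle=\langle M_{[n]}\psi_i,\psi_i\rangle+o(1)\qquad(\gamma\in S_n).\tag{3}$$

Choose a rotation-equivariant quantization $\operatorname{Op}$ of $C^\infty(S^*S^2)$, by averaging any quantization over $SO(3)$. We have $\limsup|\langle\operatorname{Op}(a)\psi_i,\psi_i\rangle|\le\sup|a|$, and $SO(3)$ is transitive on $S^*S^2$. By the Peter–Weyl theorem, it therefore suffices to show that $\langle\operatorname{Op}(a)\psi_i,\psi_i\rangle\to0$ when $a$ is a unit vector in a nontrivial irreducible subspace $E$.

Take $K$ odd primes larger than $K$. After passing to a subsequence, choose $\nu$ for each of them so that (2) holds for all $\psi_i$. Then $\mathcal A=K^{-1}\sum_pT_p/\lambda_p$ is self-adjoint and fixes $\psi_i$. The map $a\otimes\psi\mapsto\operatorname{Op}(a)\psi$ is bounded and equivariant on $E\otimes L^2(S^2)$, so
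$$|\langle\operatorname{Op}(a)\psi_i,\psi_i\rangle|\ll_E\|\mathcal A(a\otimes\psi_i)\|.$$
Expand the square of the right side. For large $i$, the diagonal terms contribute $O(1/K)$ by (B) and (1). For $p\ne q$, (3) gives
$$\langle T_pT_q(a\otimes\psi_i),a\otimes\psi_i\rangle=\sqrt{d_pd_q}\,\langle M_pM_qa,a\rangle\langle M_pM_q\psi_i,\psi_i\rangle+o(1)=O(1/K)+o(1).$$
Let $i\to\infty$ and then $K\to\infty$. ∎

The rest of the paper proves Theorem 3. All primes are now outside $\Sigma$.

We record one more consequence of (B). Let
$$X_e=\Lambda\backslash\{(x,x'):|x,x'|=e\}\cong\mathbb P^1(\mathbb Z/ne).$$
For $e'$ prime to $e$, the operator $M_{[e']}$ acts on functions on $X_e$ by moving $x$ and $x'$ simultaneously. With $\tau$ the divisor function,
$$\|M_{[e']}\|\le\tau(e')/\sqrt{e'}\quad\text{on functions of mean zero on }X_e.\tag{4}$$

## 4. Amplifiers and walks

Suppose that $v$ is a unit vector contradicting Theorem 3. Choose a real function $w$ on $X$ of mean zero with
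$$|w|\le1,\qquad\delta:=\langle wv,v\rangle>0.$$
We regard functions on $X$ as $\Lambda$-invariant functions on $V$.

For a set $\mathcal R$ of primes put $\sigma(\mathcal R)=\sum_{p\in\mathcal R}1/p$. Write $T_pv=\lambda_pv$, and call $p$ *active* if $|\lambda_p|\ge1/2$. Since $\log2>2/3$, (2) allows us to fix $\nu$ so that, for arbitrarily large integers $P$,
$$\mathcal P=\{\text{active }p\in(P,P^2]\}\quad\text{satisfies}\quad\sigma(\mathcal P)\ge1/3.$$
In particular, there are finite sets $\mathcal Q$ of active primes with $\sigma(\mathcal Q)\geq1$ as large as we wish.

We will fix $\mathcal Q$ and then let $P\to\infty$ through these values. A *large prime* is any prime in $(P,P^2]$. Unless stated otherwise, implied constants may depend on everything fixed before $P$.

For $p\in\mathcal R$, where $\mathcal R$ is $\mathcal P$ or $\mathcal Q$, put
$$a_p=\frac1{\sigma(\mathcal R)\,p\,\lambda_p},\qquad c_p=3d_p^{1/4}a_p.$$
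Then
$$\sum_{p\in\mathcal R}|a_p|\le2,\qquad c_p^2\le\frac{72}{\sigma(\mathcal R)^2p},\qquad\sum_{p\in\mathcal R}c_p^2\le\frac{72}{\sigma(\mathcal R)}.\tag{5}$$
The amplifiers
$$\mathcal A=\sum_{p\in\mathcal P}a_pT_p,\qquad h=\sum_{p\in\mathcal Q}a_pT_p$$
are self-adjoint, have norm at most $6$, and fix $v$.

### 4.1. The space of walks

A *walk* $\omega$ consists of a starting point in $V$ and, for each $p\in\mathcal P\cup\mathcal Q$, a sequence of $k_p(\omega)\ge0$ successive $p$-steps in the tree at $p$. Backtracking is allowed. No order is recorded between steps at different primes.

Let $\mathcal F$ be the $\ell^2$-space of all walks. A function on $X$ acts on $\mathcal F$ by multiplication by its value at the endpoint. Define
$$L_p\mathbf 1_\omega=d_p^{-1/2}\sum_{\omega'}\mathbf 1_{\omega'},$$
where $\omega'$ runs over the extensions of $\omega$ by one $p$-step. The $L_p$ are isometries acting on different tensor factors. In particular they commute, and $L_p^*L_q=L_qL_p^*$ for $p\ne q$.

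Let $z$ be a formal noncommutative polynomial in the $T_p$ and in functions on $X$. It acts on $\mathcal H(\rho)$. Write $\widehat z$ for the operator on $\mathcal F$ obtained by the substitution
$$T_p\mapsto3d_p^{1/4}L_p.$$

**Lemma 4.** *The spectral radius of $z$ on $\mathcal H(\rho)$ is at most $\|\widehat z\|$.*

*Proof.* Fix $x_0\in V$ and a unit vector $u\in\rho$. Let $e_x\in\mathcal H(\rho)$ be supported on $\Lambda x$, with $e_x(x)=u$. On walks starting at $x_0$, define
$$J\mathbf 1_\omega=\prod_p(3d_p^{1/4})^{-k_p(\omega)}\;e_{\operatorname{end}(\omega)}.$$
Then $J\widehat z=zJ$, as one checks on the generators.

Let $\phi\in\mathcal H(\rho)$ be a unit vector. The hypothesis on $\rho\otimes\bar\rho$ gives
$$\sum_\omega|\langle\phi,J\mathbf 1_\omega\rangle|^2=\sum_{(k_p)}\prod_p\Big(\frac{\sqrt{d_p}}9\Big)^{k_p}\Big\langle\Big(\prod_pM_p^{k_p}(\phi\otimes\bar\phi)\Big)(x_0),\,u\otimes\bar u\Big\rangle\le\sum_{(k_p)}\prod_p3^{-k_p}.$$
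Only finitely many primes occur, so $J$ is bounded, uniformly in $x_0$ and $u$. Every element of $\mathcal H(\rho)$ is an orthogonal sum of at most $|X|$ multiples of vectors $e_{x_0}$. Hence $\|z^m\|\le C\|\widehat z\|^m$, with $C$ independent of $m$. ∎

### 4.2. The words

By (B) and (1), the symmetric matrix of $M_p$ on $\ell^2(X)$ has entries
$$M_p(\xi,\xi')=|X|^{-1}+\epsilon_p(\xi,\xi'),\qquad\epsilon_p=O(d_p^{-1/2}).$$
For a large prime $p$ put
$$\kappa_p(\xi,\xi')=\frac1{|X|M_p(\xi,\xi')},\qquad T'_p=\sum_{\xi,\xi'}\kappa_p(\xi,\xi')\,\mathbf 1_\xi T_p\mathbf 1_{\xi'}.$$
This reweighting makes a single step *exactly* uniform on $X$.

On $\mathcal H(\rho)$, the operator $T_p'$ is self-adjoint and equals $T_p+O(P^{-1/2})$. For $p\in\mathcal P$, write $\widehat{T_p'}=3d_p^{1/4}L_p'$. Then $L'_p=L_p+O(P^{-1/2})$.

Fix
$$\eta=10^{-4},\qquad s=10^5,\qquad j=\lceil\log^2P\rceil.$$
Partition $\mathcal P$ into *colours* $\mathcal P_1,\dots,\mathcal P_R$. Call the partition *balanced* if $R\sum_{p\in\mathcal P_r}|a_p|\le3$ for every $r$. Define
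$$Y_r=h\Big(R^s\sum_{\substack{p_1,\dots,p_s\in\mathcal P_r\\ \text{distinct}}}a_{p_1}\cdots a_{p_s}\,(T'_{p_1}wT'_{p_2})\cdots(T'_{p_{s-1}}wT'_{p_s})\Big)h.$$

**Proposition 5.** *Let $\Delta\ge1$ be an integer, let $0<\mu<1$, and put $R=6s\Delta+2$. Suppose that $\sigma(\mathcal Q)$ is large enough in terms of $\Delta$ and $\mu$. Let $P$ be large and the partition balanced.*

*Suppose that $r_1,\dots,r_m$ consists of constant runs, each of length between $j$ and $\Delta j$, and that any $R$ consecutive runs have distinct colours. Then*
$$\|\widehat Y_{r_m}\cdots\widehat Y_{r_1}\|\le P^{O(j)}\mu^m.$$

This is proved in §§5–8.

### 4.3. Proposition 5 implies Theorem 3

Put $C_0=36\cdot12^s$. Choose an odd $\Delta$ with $C_0\sin(\pi/(2\Delta))\le\delta^{s/2}$, and put $\mu=3^{-\Delta}/2$. Fix $R$ and $\mathcal Q$ as in the proposition. For a balanced partition and large $P$, each $Y_r$ is self-adjoint on $\mathcal H(\rho)$, of norm at most $C_0$.

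The operator $Y=h(\mathcal Aw\mathcal A)^{s/2}h$ is positive, since $s/2$ is even. Jensen's inequality gives $\langle Yv,v\rangle\ge\delta^{s/2}$. Hence $y_0=\|Y\|\ge\delta^{s/2}$. Choose a unit vector $u$ with $\|Yu-y_0u\|\le1/P$.

Colour the primes of $\mathcal P$ independently and uniformly, and put $\mathcal A_r=R\sum_{p\in\mathcal P_r}a_pT_p$. Since $\sum_{\mathcal P}a_p^2=O(1/P)$, the partition is balanced with probability $1-o(1)$. For the same reason,
$$\mathbb E\|(\mathcal A_r-\mathcal A)u'\|^2=O(1/P)\|u'\|^2$$
for each deterministic vector $u'$.

In $Yu$, replace the factors $\mathcal A$ by $\mathcal A_r$ one at a time, starting from the left. Each error is a bounded operator applied to such a vector $(\mathcal A_r-\mathcal A)u'$. Removing tuples with a repeated prime then costs $O(1/P)$, and replacing $T_p$ by $T'_p$ costs $O(P^{-1/2})$. By Chebyshev's inequality, some balanced partition therefore satisfies
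$$\|Y_ru-y_0u\|=O(P^{-1/3})\qquad\text{for all }r.$$

Consider the rescaled Chebyshev polynomial
$$\chi(y)=\sin\!\Big(\Delta\arcsin\frac{y\sin(\pi/(2\Delta))}{y_0}\Big).$$
It has degree $\Delta$, and the absolute values of its coefficients sum to at most $3^\Delta$. Also $\chi(0)=0$, $\chi(y_0)=1$, and $|\chi|\le1$ on $[-C_0,C_0]$. Reading colours modulo $R$, put
$$U=\chi(Y_j)^j\cdots\chi(Y_2)^j\chi(Y_1)^j,$$
and let $U^\dagger$ be the product in the reverse order.

On $\mathcal H(\rho)$, each $\chi(Y_r)$ is a self-adjoint contraction that moves $u$ by $O(P^{-1/3})$. Thus $\|Uu-u\|=o(1)$, and $U^\dagger U=U^*U$ has spectral radius $1-o(1)$.

On $\mathcal F$, expand $U$ into monomials in the $Y_r$. Each satisfies the hypothesis of Proposition 5 with $m\ge j^2$. Hence
$$\|\widehat U\|\le3^{\Delta j^2}P^{O(j)}\mu^{j^2}=P^{O(j)}2^{-j^2}=o(1).$$
The same bound holds for $\widehat{U^\dagger}$. This contradicts Lemma 4. ∎

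## 5. Cancellation for most sets of primes

Let $b$ be a set of large primes. Let $V_b(y)$ be the set of points reached from $y\in V$ by one $p$-step for each $p\in b$. It has $d_b=\prod_{p\in b}d_p$ elements. Define the space of kernels
$$\mathcal K_b=\ell^2\big(\Lambda\backslash\{(y,x,x'):x,x'\in V_b(y)\}\big),$$
with counting measure. For $p\notin b$, the operator $M_p$ acts on it by moving all three points simultaneously.

Put $q=\prod_{p\in b}p$. By (A), the underlying set of $\mathcal K_b$ is $X\times\mathbb P^1(\mathbb Z/q^\nu)^2$. Call its $SL_2(\mathbb Z/nq^\nu)$-orbits *classes*, and let $\Pi$ be averaging over classes. Each class has at least $d_b$ elements, and $|x,x'|$ is constant on it.

The $p$-steps preserve classes. For $\nu=2$ this holds because they have square determinant. For $\nu=1$ it holds because $SL_2$ is doubly transitive on the projective line over a field. Therefore (B) and (1) give
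$$\|M_p-\Pi\|\le3d_p^{-1/2}.\tag{6}$$

**Lemma 6.** *For large $P$ there are weights $t_p\in[1/p,3/p]$ on the large primes, and a family of nonempty "bad" sets of large primes, with the following properties.*

1. *For $r\le\log^3P$, at most $P^{r/4}$ bad sets have size $r$.*
2. *If $|b|\le\log^3P$ and $b$ contains no bad set, then on $\mathcal K_b$,*
$$\Big\|\sum_{p\text{ large},\ p\notin b}t_p\sqrt{d_p}\,(M_p-\Pi)\Big\|=O(P^{-\eta}).$$

We call the sets $b$ in part 2 *good*.

*Proof.* By (B), the joint eigenvalues of the $T_p$ on $(1-\Pi)\mathcal K_b$ are $\lambda_g(p^\nu)+O(1/p)$. Consider all the representations $\pi$ that (C) attaches to these $g$, as $b$ varies. Let $b_\pi$ be the set of large primes at which $\pi$ ramifies. If $\pi$ arises from $b$, then $b_\pi\subset b$ and $q_\pi$ divides $(4nq^2)^8$.

The $\pi$ with $b_\pi=\emptyset$ lie in a finite set $\mathfrak F_0$ of nontrivial representations independent of $P$. By (D), there are real numbers $y_\pi=o(1)$ such that
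$$t_p=\frac1p\Big(2+\sum_{\pi\in\mathfrak F_0}y_\pi\lambda_\pi(p)\Big)$$
satisfies $\sum_pt_p\lambda_\pi(p)=0$ for all $\pi\in\mathfrak F_0$. Indeed, the matrix of this linear system tends to $(\log2)I$, and its right side tends to zero.

For any other $\pi$, put $z_p=t_p\lambda_\pi(p)$ for large $p\notin b_\pi$, and let $S=\sum z_p$. Call $\pi$ exceptional if $|S|>P^{-\eta}$. The bad sets are the sets $b_\pi$ of the exceptional $\pi$. Part 2 follows, because deleting the other primes of $b$ changes the sum by $O(|b|/P)$.

For part 1, suppose that $|b_\pi|=r\ge1$. The analytic conductor of $\pi$ is then at most $P^{33r}$. Put $k=700r$, and let $e_k(\pi)$ be the $k$-th elementary symmetric function of the $z_p$. We use the identity
$$k!\,e_k=\sum_{\theta\in\mathfrak S_k}\operatorname{sgn}(\theta)\prod_{\text{cycles }c\text{ of }\theta}\ \sum_pz_p^{|c|}.$$
For $u\ge2$ we have $\sum|z_p|^u\le(81/P)^{u/2}$, and at most $k^u$ permutations move exactly $u$ points. For exceptional $\pi$ it follows that
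$$|k!\,e_k/S^k-1|\le\sum_{u\ge2}(9kP^{\eta-1/2})^u\le\tfrac12.$$
Hence $|e_k(\pi)|\ge P^{-\eta k}/(2\cdot k!)$.

On the other hand, $e_k(\pi)=\sum_{(m,q_\pi)=1}\beta(m)\lambda_\pi(m)$. Here $\beta$ is independent of $\pi$, is supported in $(P^k,P^{2k}]$, and satisfies $0\le\beta(m)\le3^k/m$. Applying (E) on dyadic ranges gives
$$\sum_{|b_\pi|=r}|e_k(\pi)|^2\ll_\varepsilon(k\log P)^2\,9^kP^{2k\varepsilon}.$$
Take $\varepsilon=\eta/4$. Since $k=P^{o(1)}$, the number of exceptional $\pi$ with $|b_\pi|=r$ is at most $P^{3\eta k}\le P^{r/4}$. ∎

## 6. Mixing of the last steps of a walk

Let $b\subset\mathcal P$. If $\omega$ ends at $y$ and $x\in V_b(y)$, write $\omega x$ for the extension of $\omega$ to $x$ by one step at each prime of $b$. For $G\in\mathcal F$, define $\varrho_b(G)\in\mathcal K_b$ by
$$\varrho_b(G)(y,x,x')=\sum_{\gamma\in\Lambda}\ \sum_{\operatorname{end}(\omega)=\gamma y}G(\omega\,\gamma x)\,\overline{G(\omega\,\gamma x')}.\tag{7}$$

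For each $y\in\Lambda\backslash V$ this is a positive semidefinite matrix in $(x,x')$. The traces of these matrices sum to at most $\|G\|^2$, so $\|\varrho_b(G)\|\le\|G\|^2$.

We order kernels by positive semidefiniteness. The norm of $\mathcal K_b$ is the Hilbert–Schmidt norm, so it is monotone on positive kernels. Cauchy–Schwarz gives
$$\varrho_b\Big(\sum_i\alpha_iG_i\Big)\le\Big(\sum_i|\alpha_i|\Big)\sum_i|\alpha_i|\,\varrho_b(G_i).\tag{8}$$

Directly from the definitions, for $p\notin b$,
$$\varrho_b(wG)=W\varrho_b(G),\qquad\varrho_b(L_pG)=M_p\varrho_b(G),\qquad\varrho_b(L'_pG)=\Psi_p\varrho_b(G).\tag{9}$$
Here $W$ is multiplication by $w(x)w(x')$, and
$$\Psi_pf(y,x,x')=\mathbb E\,\big[\kappa_p(x,\tilde x)\,\kappa_p(x',\tilde x')\,f(\tilde y,\tilde x,\tilde x')\big],$$
where the average is over simultaneous $p$-steps. This defines $\Psi_p$ for every large $p\notin b$. The operators $W$, $M_p$ and $\Psi_p$ preserve positivity of kernels and preserve classes.

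**Lemma 7.** *If $b\subset\mathcal P$ is good and disjoint from $\mathcal P_r$, then*
$$\|\varrho_b(\widehat Y_rG)\|\le P^{-1}\|\varrho_b(G)\|+P^{O(1)}d_b^{-1/2}\|G\|^2.$$

*Proof.* By (8) and (9), applying $\widehat h$ increases $\|G\|$ and $\|\varrho_b(G)\|$ by at most a constant factor. For the middle factor of $\widehat Y_r$, use (8), (9) and $|a_p|\ll t_p$, and enlarge the sum by positivity. It then suffices to prove, for $\varrho=\varrho_b(G)$, that
$$\|\Phi\varrho\|\le O(P^{-2})\|\varrho\|+P^{O(1)}d_b^{-1/2}\|G\|^2,\tag{10}$$
where
$$\Phi=\sum_{p_1,\dots,p_s}\ \prod_{i=1}^s\big(t_{p_i}\sqrt{d_{p_i}}\big)\ (\Psi_{p_1}W\Psi_{p_2})\cdots(\Psi_{p_{s-1}}W\Psi_{p_s}).$$
The sum is over tuples of distinct large primes outside $b$.

Put $E_p=\sqrt{d_p}\,(\Psi_p-\Pi)$. We have $\kappa_p=1-|X|\epsilon_p+O(1/d_p)$. Insert this in $\Psi_p$, and use (6) to replace $M_p$ by $\Pi$ in the terms linear in $\epsilon_p$. This gives
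$$\Psi_p=M_p+\sum_{\xi,\xi'\in X}\epsilon_p(\xi,\xi')B_{\xi\xi'}+O(1/d_p),$$
where the operators $B_{\xi\xi'}$ have norm $O(1)$ and do not depend on $p$. Lemma 6, applied to $b$ and to $\emptyset$, now yields
$$\|E_p\|=O(1),\qquad\Big\|\sum_{p\notin b}t_pE_p\Big\|=O(P^{-\eta}).\tag{11}$$

Substitute $\sqrt{d_p}\,\Psi_p=\sqrt{d_p}\,\Pi+E_p$. This writes $\Phi=\sum_I\Phi_I$, where $I\subset\{1,\dots,s\}$ is the set of positions at which $\Pi$ is chosen. Call a class *far* if $x$ and $x'$ differ in at least $3s$ coordinates, and *near* otherwise.

*Terms with $|I|\le2$.* Remove the distinctness condition by Möbius inversion over partitions of $\{1,\dots,s\}$. In each resulting sum:

- a position in $I$ costs $O(P^2)$;
- a singleton outside $I$ gains $O(P^{-\eta})$, by (11);
- a part of size $u\ge2$ gains $\sum_pt_p^u=O(P^{-u/2})$.

Hence $\|\Phi_I\|=O(P^{4-\eta(s-2)})=O(P^{-2})$.

*Terms with $|I|\ge3$, on near classes.* The operators $W,\Psi_p,\Pi$ have norm $O(1)$ on both $\ell^1$ and $\ell^2$. Also $\|\Pi\|_{\ell^1\to\ell^2}\le d_b^{-1/2}$. Thus
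$$\|\Phi_I\|_{\ell^1\to\ell^2}\le P^{O(1)}d_b^{-1/2}.$$
Each pair $(y,x)$ has $P^{O(1)}$ near partners $x'$, and
$$2|\varrho(y,x,x')|\le\varrho(y,x,x)+\varrho(y,x',x').$$
So the $\ell^1$-norm of $\varrho$ on the near classes is at most $P^{O(1)}\|G\|^2$. This gives the second term of (10).

*Terms with $|I|\ge3$, on far classes.* Expand each $E_p$ again as $\sqrt{d_p}\,(\Psi_p-\Pi)$. Among any three positions, two are separated by a $W$. Every resulting product therefore contains a factor $\Pi\Phi'\Pi$, where $\Phi'$ is a word in $W$ and in operators $\Psi_p$ at distinct primes. This word contains at least one $W$, and no two $W$'s are adjacent.

On a given class, $\Pi\Phi'\Pi$ equals $\Pi$ times the mean of $\Phi'1$. Let $e'$ be the product of the $p^\nu$ occurring in $\Phi'$. Then
$$\Phi'1(y,x,x')=\mathbb E\,[\theta(x,\tilde x)\,\theta(x',\tilde x')],$$
where the average is over simultaneous moves with $|x,\tilde x|=e'$. Here $\theta$ is the product of the factors $w$ and $\kappa_p$ along the path prescribed by $\Phi'$. The primes are distinct, so this path is determined by its endpoints. Thus $\theta$ is a bounded function on $X_{e'}$.

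The function $\theta$ has mean zero. Indeed, each reweighted step acts on $\ell^2(X)$ as the projection onto constants, $w$ has mean zero, and no two factors $w$ are adjacent.

Let $e=|x,x'|$. The function $\Phi'1$ depends only on $(x,x')$. Its mean on the class equals its mean on $X_e$, since both are $\lim_kM_p^k\Phi'1$. That mean is the mean of $\theta\cdot M_{[e]}\theta$ on $X_{e'}$. By (4), it is
$$O(\tau(e)/\sqrt e)=O(P^{-3s}).$$
The coefficients in $\Phi$ sum to $O(P^{2s})$. Hence $\|\Phi_I\|=O(P^{-s})$ on the far classes, and (10) follows. ∎

The next lemma explains why the kernels $\varrho_b$ are useful. Polynomials in the $L_p$ and in functions on $X$ are graded by their multidegree in the $L_p$.

**Lemma 8.** *Let $Z,Z'$ be such polynomials, homogeneous of multidegrees $\mathbf k+\mathbf 1_b$ and $\mathbf k+\mathbf 1_{b'}$. Suppose that $b$, $b'$ and the support of $\mathbf k$ are pairwise disjoint. Then*
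$$|\langle ZG,Z'G\rangle|\le|X|\,\|Z\|\,\|Z'\|\,\|\varrho_b(G)\|^{1/2}\|\varrho_{b'}(G)\|^{1/2}.$$

*Proof.* A walk contributing to the inner product is uniquely of the form $\omega z\zeta$. Here $\omega$ ends at some $y$, the point $z$ lies in $V_{b\cup b'}(y)$, and $\zeta$ is a walk of multidegree $\mathbf k$ from $z$. The point $z$ corresponds to a pair $(x,x')\in V_b(y)\times V_{b'}(y)$. We have
$$ZG(\omega z\zeta)=G(\omega x')\,Z(x',z,\zeta),\qquad Z'G(\omega z\zeta)=G(\omega x)\,Z'(x,z,\zeta),$$
with $\Lambda$-invariant coefficients.

The inner product is therefore the sum, over triples $(y,x,x')$ modulo $\Lambda$, of the product of two kernels. The first is
$$F=\sum_\zeta Z(x',z,\zeta)\overline{Z'(x,z,\zeta)}.$$
By Cauchy–Schwarz,
$$\|F\|_2^2\le\sum_{z\in\Lambda\backslash V}\Big(\sum_{x',\zeta}|Z(x',z,\zeta)|^2\Big)\Big(\sum_{x,\zeta}|Z'(x,z,\zeta)|^2\Big)\le|X|^2\|Z\|^2\|Z'\|^2.$$
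For the last inequality, bound the sum of products by the product of the sums, and count orbits by their starting points.

The second kernel is the off-diagonal block of the positive semidefinite matrix defined by (7) on $V_b(y)\sqcup V_{b'}(y)$. The diagonal blocks are $\varrho_b(G)$ and $\varrho_{b'}(G)$. So this block has the form $\varrho_{b'}^{1/2}C\varrho_b^{1/2}$ with $C$ a contraction. By Hölder's inequality, its Hilbert–Schmidt norm is at most $\|\varrho_b\|^{1/2}\|\varrho_{b'}\|^{1/2}$. ∎

## 7. Words in few primes

For $u\subset\mathcal Q$ put $L_u=\prod_{p\in u}L_p$. Let $\bar w_u$ be the mean of $w(x)w(x')$ on $X_e$, where $e=\prod_{p\in u}p^\nu$. By (B) and (1),
$$|\bar w_u|\le\prod_{p\in u}3d_p^{-1/2}.$$

**Lemma 9.** *For $p,q\in\mathcal P$ and $u,u'\subset\mathcal Q$, the operators*
$$L_p^*wL_q\qquad\text{and}\qquad L_p^*\big(wL_u^*L_{u'}w-\bar w_{u\triangle u'}L_u^*L_{u'}\big)L_q$$
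*have norm $O(P^{-1/4})$.*

*Proof.* View the middle factor as a matrix indexed by the $\mathcal Q$-components of walks. It has $O(1)$ nonzero entries in each row and column. Each entry is a bounded scalar times multiplication by a function $f$ of mean zero on some $X_e$, with $e=O(1)$. In the first case $f=w$. In the second, $f(x,x')=w(x)w(x')-\bar w_{u\triangle u'}$. By Schur's test, it suffices to bound $L_p^*fL_q$.

If $p=q$, this is multiplication by $M_pf$, which is $O(P^{-1/2})$ pointwise.

If $p\ne q$, it is a direct sum of zero and of matrices
$$(d_pd_q)^{-1/2}\big(f(\mathbf y_{\alpha\beta})\big)_{\alpha,\beta}.$$
Here $\mathbf y_{\alpha\beta}$ is obtained from $\mathbf y\in X_e$ by a $p$-step $\alpha$ and a $q$-step $\beta$. The fourth power of the norm of such a matrix is at most
$$\mathbb E_{\alpha,\alpha'}\big|\mathbb E_\beta f(\mathbf y_{\alpha\beta})f(\mathbf y_{\alpha'\beta})\big|^2.$$

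We may average this over $\mathbf y$, at the cost of a factor $|X_e|=O(1)$. Except with probability $O(1/p)$, the endpoints of $\alpha$ and $\alpha'$ are at distance $2\nu$. These configurations form $X_{ep^{2\nu}}$, and their contribution is at most the mean square of $M_qf_2$, where $f_2=f(\mathbf y_\alpha)f(\mathbf y_{\alpha'})$.

The mean of $f_2$ is the mean of $f\cdot M_{[p^{2\nu}]}f$, which is $O(1/p)$ by (4). Applying (4) again, the mean square of $M_qf_2$ is $O(1/P)$. ∎

Put $H=\widehat h=\sum_{p\in\mathcal Q}c_pL_p$. Let $1\le N\le\log^3P$. The symbol $\mathsf L$ denotes any operator
$$N^{-1/2}\sum_{p\in B}L_p,\qquad B\subset\mathcal P,\quad|B|\le N,$$
where $B$ may change at each occurrence. Define $\mathsf L'$ in the same way from the $L'_p$.

**Lemma 10.** *There is an absolute constant $C$ such that, for large $P$, any product of $m$ operators of the form $H(\mathsf L'w\mathsf L')^{s/2}H$ has norm at most $P\,(C/\sigma(\mathcal Q))^m$.*

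*Proof.* All individual factors have norm at most $P^{o(1)}$, and $\|\mathsf L'-\mathsf L\|\le P^{-1/2+o(1)}$.

Write
$$H^2=\sum_{p\in\mathcal Q}c_p^2L_p^2+2\sum_{|u|=2}c_uL_u,\qquad c_u=\prod_{p\in u}c_p.$$
Both $\alpha=\sum_{\mathcal Q}c_p^2$ and $\beta=3\sum_{\mathcal Q}|c_p|d_p^{-1/2}$ are at most an absolute constant divided by $\sigma(\mathcal Q)$. This follows from (5) and the convergence of $\sum p^{-5/4}$. Moreover,
$$\sum_{|u|=|u'|=2}|c_uc_{u'}\bar w_{u\triangle u'}|\le\alpha^2+\alpha\beta^2+\beta^4.$$
The first sum in $H^2$ has norm at most $\alpha$. For the second, expand the square and use Lemma 9. We obtain
$$\|H^2w\mathsf LG\|\le\varepsilon\|\mathsf LG\|+P^{-1/8+o(1)}\|G\|,\tag{12}$$
where $\varepsilon$ is an absolute constant divided by $\sigma(\mathcal Q)$.

By the commutation relations, $(\mathsf L\mathsf L)^*\mathsf L\mathsf L$ is a scalar at most $2$, plus $P^{o(1)}$ terms whose rightmost factor is some $L_p^*$ with $p\in\mathcal P$. These $L_p^*$ commute with $H$. So Lemma 9 and (12) give, for $\iota\in\{0,1\}$,
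$$\|\mathsf L'H^{2\iota}\mathsf L'w\,\mathsf L'G\|\le2\varepsilon^\iota\|\mathsf L'G\|+P^{-1/9}\|G\|.\tag{13}$$

Write the product in the lemma as
$$(H\mathsf L'w)\,F_{sm/2-1}\cdots F_1\,(\mathsf L'H),\qquad F_i=\mathsf L'H^{2\iota_i}\mathsf L'w.$$
Exactly $m-1$ of the $\iota_i$ equal $1$. Starting from a unit vector $G_{-1}$, put $G_0=\mathsf L'HG_{-1}$ and $G_i=F_iG_{i-1}$. By (13),
$$\|G_i\|\le2\varepsilon^{\iota_i}\|G_{i-1}\|+P^{-1/10}\|G_{i-2}\|.$$
Since $\varepsilon$ is fixed, induction gives $\|G_i\|\le P^{o(1)}\prod_{l\le i}(4\varepsilon^{\iota_l})$ for large $P$. The product thus has norm at most $P(2^s\varepsilon)^m$. ∎

## 8. Proof of Proposition 5

**Lemma 11.** *Let $Z$ be a product of $m\le2\Delta j$ operators $\widehat Y_r$, and put $N=sm$. Suppose that*
$$\|\varrho_b(G)\|\le\Theta^2d_b^{-1/2}$$
*for every good $b$ with $|b|\le N$ whose primes have colours occurring in $Z$. Then*
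$$\|ZG\|\le P^3\big(C_1/\sigma(\mathcal Q)\big)^m\,\Theta,$$
*where $C_1$ depends only on $R$.*

*Proof.* In this proof $C$ depends only on $R$, and $\sigma=\sigma(\mathcal Q)$. For a multidegree $\mathbf k$ put
$$|\mathbf k|=\sum_{p\in\mathcal P}k_p,\qquad c^{\mathbf k}=\prod_{p\in\mathcal P}|c_p|^{k_p}.$$
Decompose $Z=\sum Z_{\mathbf k}$ into homogeneous parts. Each has $|\mathbf k|=N$. We first claim that
$$\|Z_{\mathbf k}\|\le P\,(C/\sigma)^mN^{N/2}c^{\mathbf k}.\tag{14}$$

In $Z$, keep only the large primes in the support of $\mathbf k$, and replace their coefficients $c_p$ by $1$. Call the result $\widetilde Z$. A homogeneous part is obtained by conjugating by the unitaries $\mathbf 1_\omega\mapsto\prod_pz_p^{k_p(\omega)}\mathbf 1_\omega$, $|z_p|=1$, and taking a Fourier coefficient. Hence $\|Z_{\mathbf k}\|\le c^{\mathbf k}\|\widetilde Z\|$.

If the primes receive independent uniform labels in $\{1,\dots,s\}$, then
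$$\mathbf 1(p_1,\dots,p_s\text{ distinct})=s^s\,\mathbb P(p_i\text{ has label }i\text{ for every }i).$$
Use this independently in each of the $m$ factors. It expresses $\widetilde Z$ as $(Rs)^NN^{N/2}$ times an average of the products in Lemma 10. This proves (14).

Next write each $\mathbf k$ as $\mathbf k_0+\mathbf 1_B$, by a fixed rule. The part $\mathbf k_0$ contains:

- all the degrees at $\mathcal Q$;
- all repeated large primes, with their full multiplicities;
- a maximal disjoint family of bad sets among the remaining primes.

Then $B$ is good and disjoint from the support of $\mathbf k_0$.

Let $Z^{\mathbf k_0}$ be the sum of the $Z_{\mathbf k}$ with a given $\mathbf k_0$. All the corresponding sets $B$ have size $N'=N-|\mathbf k_0|$. Apply Lemma 8 to each pair $B,B'$, with $b=B\setminus B'$ and $b'=B'\setminus B$. By (14),
$$\|Z^{\mathbf k_0}G\|^2\le|X|P^2(C/\sigma)^{2m}N^N(c^{\mathbf k_0})^2\,\Theta^2\sum_{B,B'}\ \prod_{p\in B\cap B'}c_p^2\prod_{p\in B\triangle B'}|c_p|d_p^{-1/4}.$$
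By (5), $\sum_{\mathcal P}c_p^2\le216$ and $\sum_{\mathcal P}|c_p|d_p^{-1/4}\le6$. The sum over $B,B'$ is therefore at most
$$\sum_{i=0}^{N'}\frac{216^{N'-i}}{(N'-i)!}\,\frac{36^i}{i!^2}\le\frac{252^{N'}}{N'!}.$$
Since $N^{N'}/N'!\le e^N$, we obtain
$$\|Z^{\mathbf k_0}G\|\le|X|^{1/2}P\,(C/\sigma)^m\,\Theta\,N^{|\mathbf k_0|/2}c^{\mathbf k_0}.$$

Finally sum over $\mathbf k_0$. There are at most $(2m+1)^{|\mathcal Q|}\le P$ choices of the degrees at $\mathcal Q$. By (5) and Lemma 6, the sum of $N^{|\mathbf k_0|/2}c^{\mathbf k_0}$ over the other choices is at most
$$\prod_{p\in\mathcal P}(1+2Nc_p^2)\cdot\exp\Big(\sum_{r=1}^NP^{r/4}(648N/P)^{r/2}\Big)\le e^{432N+1}.$$
Since $N=sm$, the lemma follows. ∎

*Proof of Proposition 5.* Require that $C_1/\sigma(\mathcal Q)\le\mu/2$. Let $G_0$ be a unit vector and put $G_i=\widehat Y_{r_i}G_{i-1}$. Let
$$\Theta=\max_{0\le i\le m}\mu^{-i}\|G_i\|,$$
and suppose that the maximum is attained at $m_*$. If $m_*\le R\Delta j$, then the trivial bound $\|\widehat Y_r\|\le P^{O(1)}$ gives $\Theta\le P^{O(j)}$, as required.

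Suppose instead that $m_*>R\Delta j$. Let $m_0+1$ be the first index of the run preceding the run that contains $m_*$. Then
$$G_{m_*}=ZG_{m_0},\qquad j\le m_*-m_0\le2\Delta j,$$
and $Z$ involves two colours. The $(R-2)j=6s\Delta j$ factors immediately before $Z$ involve neither of them.

Let $b$ be a good set of at most $2s\Delta j$ primes of these two colours. Lemma 7 applies to each of the $3|b|$ factors before $Z$. Put $\Theta_0=\Theta\mu^{m_0}$, so that $\|G_{m_0-l}\|\le\Theta_0\mu^{-l}$. Iterating Lemma 7 gives
$$\|\varrho_b(G_{m_0})\|\le\Theta_0^2\Big((P\mu^2)^{-3|b|}+P^{O(1)}d_b^{-1/2}\sum_{l\ge1}(P\mu^2)^{-l}\Big)\le P^{O(1)}\Theta_0^2\,d_b^{-1/2}.$$
The last step uses $d_b^{1/2}\le(2P^2)^{|b|}$.

Lemma 11 now yields
$$\Theta\mu^{m_*}=\|ZG_{m_0}\|\le P^{O(1)}(\mu/2)^{m_*-m_0}\,\Theta_0\le P^{O(1)}2^{-j}\,\Theta\mu^{m_*}.$$
This is impossible for large $P$, because $j\ge\log^2P$. ∎

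This completes the proof of Theorem 3, and hence of Theorems 1 and 2.
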